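\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\jJ}{\mathcal J}
\newcommand{\bB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\mM}{\mathcal M}
\newcommand{\oO}{\mathcal O}
\newcommand{\pP}{\mathcal P}
\newcommand{\wW}{\mathcal W}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\mathrm{reg}}

\title{Super-rigidity in dimension four: stable failure and flexibility}
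\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wendl proved that simple pseudoholomorphic curves of index~$0$ are generically super-rigid in dimensions at least six, and in dimension four if their genus is at most one. We settle the remaining case in the negative. In dimension four and in every genus $g\ge2$, super-rigidity fails on nonempty $C^1$-open sets of compatible almost complex structures, and the first failure can be placed at any prescribed covering degree. We then prove a substitute that holds in all genera. On any closed symplectic four-manifold, all simple index~$0$ curves below a given area are super-rigid for a set of structures that is $C^1$-open and $C^{0,\alpha}$-dense for every $\alpha<1$. The first result shows that this range of $\alpha$ is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection*{Motivation}
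A pseudoholomorphic curve of index~$0$ is accompanied by its branched covers, which usually move in families of the wrong dimension. These families can still be counted by means of obstruction bundles, provided that no other curves accumulate on them. The linear condition that guarantees this is \emph{super-rigidity}: the normal Cauchy-Riemann operator should remain injective after pullback by every branched cover.

Confirming a conjecture of Bryan and Pandharipande \cite{BP}, Wendl \cite[Theorem~A]{W} proved that for generic compatible $J$, every simple index~$0$ curve is super-rigid if the ambient dimension is at least six. In dimension four he obtained the same conclusion for genus $0$ and~$1$, and left higher genus open \cite[\S2.3]{W}. Two examples suggest opposite answers. In both, $N$ is the normal bundle of an immersed index~$0$ curve of genus $g\ge2$ in a four-manifold, so that $\deg N=g-1$, and $K$ is the canonical bundle of the curve.

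\begin{example}\label{ex:int}
If $J$ is integrable, then $N^2$ has a nontrivial holomorphic section by Riemann-Roch. Its square root is a holomorphic section of $N$ over a cover of degree at most two, so the curve is not super-rigid. This alone decides nothing, since integrable structures are far from generic.
\end{example}

\begin{example}\label{ex:LP}
If $N^2\cong K$, Lee and Parker \cite{LP} showed that a suitable antilinear perturbation of the Dolbeault operator is injective on all branched covers. Super-rigid curves of every genus therefore exist for special non-integrable~$J$.
\end{example}

\subsubsection*{Results}
We show that both kinds of behavior occur on open sets. The first disproves generic super-rigidity in every genus $g\ge2$ (Theorem~\ref{thm:fail}), so the range of dimensions and genera in Wendl's theorem cannot be enlarged. The second can be imposed on all curves below a given area at once, by a perturbation of $J$ that is small in H\"older norms (Theorem~\ref{thm:flex}).

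\subsubsection*{The difficulty}
A single counterexample takes only a few lines (Example~\ref{ex:Kahler}). The positive result is more delicate. Making one curve super-rigid requires a change of $J$ that is not $C^1$-small, and this may create new curves, which then have to be treated in turn. For the process to end, no new curve may appear close to the original one. We achieve this by joining the normal operator to one of Lee-Parker type through \emph{invertible} operators, and running through this path slowly as a function of the logarithm of the distance to the curve.

\subsubsection*{Outlook}
The area bound in Theorem~\ref{thm:flex} is arbitrary but finite. Our construction does not converge to a smooth structure as the bound tends to infinity, and we do not know whether the bound can be dropped from the density statement. We also do not know whether the failure of super-rigidity can be $C^\infty$-generic on a closed four-manifold.

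\subsection{Failure and flexibility theorems}

Let $(M,\omega)$ be a closed symplectic four-manifold and $\jJ$ its space of smooth compatible almost complex structures. Curves $u:\Sigma\to M$ are closed, connected and nonconstant. The \textbf{area} of $u$ is $\int u^*\omega$, and its \textbf{index} is
\[
\ind(u)=-\chi(\Sigma)+2c_1(u).
\]
A simple immersed curve of index~$0$ is \textbf{$k$-rigid} if the pullback of its normal operator $D_u^N$ by every holomorphic branched cover of degree at most $k$ is injective. It is \textbf{super-rigid} if it is $k$-rigid for all~$k$.

\begin{theorem}[stable failure]\label{thm:fail}
Suppose $J_0\in\jJ$ admits a simple immersed curve $u$ of index~$0$ and genus $g\ge2$, and let $d\ge2$. There is a $C^1$-open set $\oO_d\subset\jJ$, with $J_0$ in its $C^{0,\alpha}$-closure for every $\alpha<1$, such that each $J\in\oO_d$ admits a simple immersed index~$0$ curve $u_J$ of genus $g$ and class $[u]$ with the following properties:
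\begin{enumerate}
\item $u_J$ is $(d-1)$-rigid but not $d$-rigid.
\item Some sequence of simple $J$-holomorphic curves converges to a possibly nodal $d$-fold cover of~$u_J$.
\end{enumerate}
\end{theorem}

By (1), super-rigidity cannot be tested on covers of bounded degree. By (2), its main geometric consequence fails as well.

\begin{cor}\label{cor:iff}
The following are equivalent:
\begin{enumerate}
\item For generic $J\in\jJ$, all simple index~$0$ curves are super-rigid.
\item The same holds for a $C^1$-dense set of $J\in\jJ$.
\item No $J\in\jJ$ admits a simple immersed index~$0$ curve of genus at least two.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by Theorem~\ref{thm:fail}. Simple index~$0$ curves are generically immersed \cite[Appendix~A]{W}, so (3) implies (1) by \cite[Theorem~A]{W}.
\end{proof}

Condition (3) holds if $c_1(M)$ is torsion or a positive multiple of $[\omega]$. It fails whenever $M$ contains a connected embedded symplectic surface of genus $g\ge2$ and self-intersection $g-1$. For any such $g$, an example is the zero section of the ruled surface $\mathbb P(N\oplus\CC)$ with $\deg N=g-1$. Another is a smooth plane quartic blown up at $14$ of its points.

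Such a surface also exists whenever $b_2^+(M)>1$ and $c_1(M)^2>0$. Indeed, Taubes \cite{T} shows that for $b_2^+>1$ the canonical class is represented by an embedded symplectic surface. By adjunction, each component $C$ has genus $1+C\cdot C$, and some component has $C\cdot C>0$.

\begin{theorem}[flexibility]\label{thm:flex}
For every $E>0$ there is a subset $\jJ_E\subset\jJ$, open in $C^1$ and dense in $C^{0,\alpha}$ for every $\alpha<1$, such that for $J\in\jJ_E$ the simple index~$0$ curves of area at most $E$ are finite in number and are all super-rigid.
\end{theorem}

For these $J$, the nodal covers of each such curve form open and closed subsets of the compactified moduli spaces \cite[Corollary~2.4]{W}. If condition (3) above fails and $E$ is large, Theorem~\ref{thm:fail} shows that $C^{0,\alpha}$ cannot be replaced by~$C^1$.

\subsection{Earlier work}

Wendl's proof, also presented by Doan and Walpuski \cite{DW1}, is a dimension count. In dimension four it allows the covers with $r$ critical values and nontrivial kernel to form families of dimension $r-1$, and so is inconclusive. The notion of $k$-rigidity goes back to Eftekhary \cite{E}. Walls of failure of $2$-rigidity, in the setting relevant to dimension six, are studied in \cite{DW2}.

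We take the rescaling of normal fibers from \cite[Appendix~B]{W}. The operators of Example~\ref{ex:LP}, their injectivity and their signs are due to Lee and Parker \cite{LP}. Our induction on area is inspired by Ionel and Parker \cite{IP}, who deform a curve in a six-manifold to one of Lee-Parker type and induct over the curves created along the way. They keep track of Gromov-Witten contributions, whereas we need one almost complex structure that works for all the curves simultaneously. Spectral curves are classical, see \cite{BNR}.

In \S\ref{sec:idea} we state three propositions and deduce the theorems from them. The propositions are proved in \S\S\ref{sec:spectral}--\ref{sec:tube}. The appendix treats perturbations of $J$ that are small only in $C^0$ or~$C^1$.

\section{The main idea}\label{sec:idea}

\subsection{Some definitions}

Let $\pi:N\to\Sigma$ be a real vector bundle of rank two over a closed connected surface. Fix metrics on $\Sigma$ and $N$ and a connection $\nabla$. By an \textbf{operator} on $N$ we mean a real-linear Cauchy-Riemann type operator, together with the complex structures $j$ on $\Sigma$ and $i$ on the fibers to which it refers. It has the form
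\[
D\eta=\nabla\eta+i\circ\nabla\eta\circ j+(\gamma\eta)\circ j
\]
for a bundle map $\gamma:N\to\overline{\operatorname{Hom}}_\CC(T\Sigma,N)$. We say that operators are $C^0$-close if their triples $(j,i,\gamma)$ are uniformly close. Real bundle automorphisms $G$ act on operators by $G^*D=G^{-1}DG$.

In the splitting of $TN$ into horizontal and vertical parts, $D$ defines an almost complex structure on the total space,
\[
J_D(z,\eta)=\begin{pmatrix}j&0\\ \gamma\eta&i\end{pmatrix}.
\]
The $J_D$-holomorphic maps are precisely the pairs $(\varphi,\eta)$ with $\varphi$ a holomorphic map to $\Sigma$ and $\eta\in\ker\varphi^*D$. Moreover, $J_D$ is tamed by a symplectic form near the zero section. For both facts see \cite[Appendix~B]{W}.

Now let $u$ be an immersed $J$-holomorphic curve with normal bundle $N$. Pull $J$ back to a neighborhood of the zero section by a tubular neighborhood map, and write it in blocks $J_{kl}(z,\eta)$. Then $D_u^N$ is the operator with
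\begin{equation}\label{eq:normal}
j=J_{11}(z,0),\qquad i=J_{22}(z,0),\qquad \gamma\eta=\partial_\eta J_{21}(z,0).
\end{equation}
If $\Phi_r$ denotes fiberwise multiplication by $r$, it follows that
\begin{equation}\label{eq:rescale}
\Phi_r^*J\to J_{D_u^N}\quad\text{uniformly on compact sets as }r\to0.
\end{equation}
The curve is Fredholm regular if and only if $D_u^N$ is surjective \cite[Proposition~2.2]{W}.

Any map $C^1$-close to $u$ parametrizes the graph of a $C^1$-small section $\eta$. This graph is holomorphic for a structure $J'$ if and only if
\begin{equation}\label{eq:graph}
F_{J'}(\eta):=\big(J'_{21}+J'_{22}\nabla\eta-\nabla\eta\circ(J'_{11}+J'_{12}\nabla\eta)\big)\circ j=0,
\end{equation}
where the blocks are evaluated at $(z,\eta(z))$. The linearization of $F_J$ at $0$ is~$D_u^N$.

We define $k$-rigidity and super-rigidity for operators as for curves, and introduce two further notions.

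\begin{defn}
An operator $D$ is \textbf{uniformly super-rigid} if there is a constant $c>0$ such that
\begin{equation}\label{eq:uniform}
\|D\eta\|_{L^2}\ge c\|\eta\|_{W^{1,2}}
\end{equation}
for every finite set $\Theta\subset\Sigma$, every finite covering of $\Sigma\setminus\Theta$, and every compactly supported smooth section $\eta$ over that covering. Here $D$, $\nabla$ and the metrics are pulled back from~$\Sigma$.

For $d\ge2$, we say that $D$ \textbf{fails stably in degree $d$} if there is a compact set $Z\subset N$ such that every smooth almost complex structure defined near $Z$, and sufficiently $C^0$-close to $J_D$ on $Z$, has a simple curve in $Z$ homologous to $d[\Sigma]$.
\end{defn}

A simple curve of class $d[\Sigma]$ with $d\ge2$ cannot lie in the zero section. Hence an operator that fails stably in degree $d$ is not $d$-rigid.

\begin{lemma}\label{lem:open}
Uniformly super-rigid operators are super-rigid. Moreover, $k$-rigidity, uniform super-rigidity and stable failure in degree $d$ are $C^0$-open conditions, invariant under bundle automorphisms.
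\end{lemma}
\begin{proof}
Let $\eta\in\ker\varphi^*D$, and let $\Theta$ be the set of critical values of $\varphi$. Choose logarithmic cutoff functions $\chi_n$ that vanish near $\Theta$, tend to $1$ off $\Theta$, and satisfy $\|d\chi_n\|_{L^2}\to0$. Applying \eqref{eq:uniform} to $\chi_n\eta$ gives $\eta=0$.

Invariance under automorphisms is clear, as is the openness of stable failure. If $D'$ is close to $D$, then $|D'\eta-D\eta|\le\epsilon(|\eta|+|\nabla\eta|)$ pointwise on every covering. So \eqref{eq:uniform} is an open condition.

Finally, suppose $D_\nu\to D$ and no $D_\nu$ is $k$-rigid. Then $J_{D_\nu}$ has a curve of degree between $1$ and $k$ that is not contained in the zero section, and we may take it to be simple. Fix a closed disk bundle on which $J_D$ is tamed, and rescale each curve so that it lies in this bundle and touches its boundary. The areas are bounded, and so are the genera by the adjunction inequality. Theorem~\ref{thm:IS} gives a connected nodal limit, which has a nonconstant component touching the boundary. Since fibers contain no closed curves, this component has degree between $1$ and $k$. Thus $D$ is not $k$-rigid.
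\end{proof}

\subsection{Linear results and their realization}

In the next two propositions, $(\Sigma,j)$ is a closed Riemann surface of genus $g$ and $(N,i)$ is a complex line bundle of degree $g-1$. All operators refer to these $j$ and $i$, and therefore have index~$0$.

\begin{prop}[see \S\ref{sec:spectral}]\label{prop:fail}
If $g\ge2$ and $d\ge2$, some operator on $N$ is $(d-1)$-rigid and fails stably in degree~$d$.
\end{prop}

\begin{prop}[see \S\ref{sec:wall}]\label{prop:path}
If $g\ge1$, every invertible operator on $N$ is joined by a smooth path of invertible operators to a uniformly super-rigid one.
\end{prop}

The third proposition transfers these results to $M$. Recall that a simple closed curve has finitely many non-injective points, and that distinct simple closed curves meet in finitely many points.

\begin{prop}[see \S\ref{sec:tube}]\label{prop:realize}
Let $u:\Sigma\to M$ be a simple immersed $J$-holomorphic curve of index~$0$, and let $P\subset\Sigma$ be a finite set containing its non-injective points. Let $\{D_t\}_{t\in[0,1]}$ be a smooth path of operators with fixed $j,i$ and $D_0=D_u^N$, and let $\mathcal V$ be a $C^0$-neighborhood of $D_1$. Then there is a sequence $J_\nu\in\jJ$ such that:
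\begin{enumerate}
\item $J_\nu\to J$ in $C^0$, and the sequence is bounded in $C^1$.
\item $J_\nu=J$ along $u(\Sigma)$, and also outside a sequence of neighborhoods shrinking to a compact subset of $u(\Sigma\setminus P)$.
\item Up to a bundle automorphism, the normal operator of $u$ with respect to $J_\nu$ lies in $\mathcal V$.
\item If every $D_t$ is invertible, then any sequence of $J_\nu$-holomorphic curves converging to $u$ in $C^1$ eventually consists of reparametrizations of~$u$.
\end{enumerate}
\end{prop}

By interpolation, (1) implies that $J_\nu\to J$ in $C^{0,\alpha}$ for every $\alpha<1$.

\subsection{Curves of bounded area}

Call $J\in\jJ$ \textbf{$E$-regular} if the following hold for curves of area at most $E$:
\begin{itemize}
\item simple curves have nonnegative index;
\item simple curves of index~$0$ are immersed;
\item unbranched covers of simple index~$0$ curves, including those of degree one, are Fredholm regular.
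\end{itemize}
By \cite[Theorem~B and Appendix~A]{W}, there is a $C^\infty$-dense set $\jJ^\reg\subset\jJ$ whose elements are $E$-regular for every~$E$.

\begin{lemma}\label{lem:compact}
Let $J$ be $E$-regular, and let $J_\nu\in\jJ$ converge to $J$ in $C^0$ and be bounded in $C^1$. Let $v_\nu$ be $J_\nu$-holomorphic curves of area at most $E$ and index at most~$0$. After reparametrization, a subsequence converges in $C^1$ to an unbranched cover of a simple index~$0$ curve of~$J$.
\end{lemma}
\begin{proof}
Representing $c_1(M)$ by a closed $2$-form shows that $|c_1(v_\nu)|\le CE$. Since $\ind(v_\nu)\le0$, the genera are bounded. Theorem~\ref{thm:IS} gives a stable limit with components $w_k:S_k\to M$. If $S_k$ carries $n_k$ nodal points, then along the subsequence
\[
\ind(v_\nu)=\sum_k\big(-\chi(S_k)+2c_1(w_k)+n_k\big).
\]
A constant component contributes a positive amount, by stability. A nonconstant one has the form $u\circ\varphi$ with $u$ simple. By Riemann-Hurwitz it contributes $\deg(\varphi)\ind(u)+Z(d\varphi)+n_k\ge0$, where $Z(d\varphi)$ counts branch points. As the sum is nonpositive, there are no nodes, $\varphi$ is unbranched and $\ind(u)=0$. The convergence is in $C^1$ by Lemma~\ref{lem:C1}.
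\end{proof}

If $u$ is an immersed regular index~$0$ curve, Lemma~\ref{lem:deform} shows that every $J'$ that is $C^1$-close to $J$ has a unique curve $u_{J'}$ near $u$. The normal operator of $u_{J'}$ is $C^0$-close to that of~$u$.

\begin{lemma}\label{lem:stable}
An $E$-regular $J$ has only finitely many simple index~$0$ curves of area at most $E$. For $J'$ sufficiently $C^1$-close to $J$, their deformations are the only such curves for~$J'$.
\end{lemma}
\begin{proof}
Let $J_\nu\to J$ in $C^1$, and let $v_\nu$ be simple $J_\nu$-holomorphic curves of index~$0$ and area at most $E$. A subsequence converges to an unbranched cover $u\circ\varphi$, which is immersed and regular of index~$0$. The curves $u_{J_\nu}\circ\varphi$ have the same limit, so by uniqueness they eventually agree with $v_\nu$ up to reparametrization. Since $v_\nu$ is simple, $\deg\varphi=1$. This proves the second claim, and taking $J_\nu=J$ proves the first.
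\end{proof}

\subsection{Proof of the main theorems modulo the three propositions}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
Apply Proposition~\ref{prop:realize} to the straight path from $D_u^N$ to the operator of Proposition~\ref{prop:fail}. By Lemma~\ref{lem:open}, we obtain $J_\nu\to J_0$ in every $C^{0,\alpha}$ such that the normal operator of $u$ for $J_\nu$ is $(d-1)$-rigid and fails stably in degree $d$. In particular this operator is invertible.

By Lemmas~\ref{lem:deform} and~\ref{lem:open}, each $J_\nu$ has a $C^1$-open neighborhood on which $u$ deforms to a simple immersed curve $u_J$ whose normal operator has the same two properties. Let $\oO_d$ be the union of these neighborhoods. This proves~(1).

For (2), pull $J$ back to the normal bundle of $u_J$. By \eqref{eq:rescale} and stable failure, $\Phi_r(Z)$ contains a simple $J$-holomorphic curve of class $d[\Sigma]$ for every small $r>0$. Its image in $M$ is simple too: the curve passes over a fixed small disk of injective points of $u_J$, and points of a thin tube over this disk have only one preimage under the tubular neighborhood map. These curves have fixed area, and bounded genus by adjunction. As $r\to0$, a subsequence therefore converges to a stable curve of degree $d$ in the zero section.
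\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
For $J\in\jJ^\reg$, call a simple index~$0$ curve \emph{bad} if it has positive genus and its normal operator is not uniformly super-rigid. Let $a(J)\in(0,\infty]$ be the least area of a bad curve, which is well defined by Lemma~\ref{lem:stable}. We claim that if $a=a(J)$ is finite, then there exist $J'\in\jJ^\reg$, arbitrarily $C^{0,\alpha}$-close to $J$, with
\[
a(J')>E':=\tfrac32a.
\]

Let $u_1,\dots,u_m$ be the simple index~$0$ curves of area at most $E'$. For each bad $u_k$, apply Proposition~\ref{prop:realize} to the path given by Proposition~\ref{prop:path}. In doing so, include in $P$ all points where $u_k$ meets the other $u_l$, and let $\mathcal V$ consist of uniformly super-rigid operators. For large $\nu$, the modifications have disjoint supports, and each vanishes on a fixed neighborhood of the other curves. They thus combine into one sequence $J_\nu$. Every $u_k$ is $J_\nu$-holomorphic, and those of positive genus are now uniformly super-rigid.

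For large $\nu$, the $u_k$ are the only simple $J_\nu$-holomorphic curves of index at most~$0$ and area at most $E'$. Otherwise Lemma~\ref{lem:compact} gives a sequence of other such curves converging in $C^1$ to an unbranched cover $u_k\circ\varphi$ of area at most $E'$. There are two cases.
\begin{itemize}
\item If $u_k$ was not bad, then $J_\nu=J$ near it. The cover $u_k\circ\varphi$ is regular of index~$0$, hence isolated, which is a contradiction.
\item If $u_k$ was bad, its area is at least $a$, so $\deg\varphi=1$. This contradicts Proposition~\ref{prop:realize}(4).
\end{itemize}

It follows that $J_\nu$ is $E'$-regular for large $\nu$. Indeed, the multiple covers of the modified curves have area greater than $E'$, and nothing has changed near the other curves. By Lemmas~\ref{lem:stable}, \ref{lem:deform} and~\ref{lem:open}, any $J'\in\jJ^\reg$ sufficiently close to such a $J_\nu$ satisfies $a(J')>E'$. This proves the claim.

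Starting from any $J\in\jJ^\reg$, finitely many applications of the claim give $J'\in\jJ^\reg$ with $a(J')>E$, as close to $J$ in $C^{0,\alpha}$ as we wish. By the same three lemmas, $J'$ has a $C^1$-open neighborhood on which the simple index~$0$ curves of area at most $E$ are finite in number, immersed, and super-rigid if their genus is positive. Immersed index~$0$ spheres are always super-rigid \cite[Proposition~7.1]{W}. Let $\jJ_E$ be the union of these neighborhoods over all $J'\in\jJ^\reg$ with $a(J')>E$.
\end{proof}

\section{Spectral curves and stable failure}\label{sec:spectral}

\subsection{A first counterexample}

\begin{lemma}\label{lem:criterion}
If $J_D$ has an embedded Fredholm regular curve $C$ of degree $d\ge2$, then $D$ fails stably in degree~$d$.
\end{lemma}
\begin{proof}
Let $Z$ be a closed tubular neighborhood of $C$. By Lemma~\ref{lem:C0}, every structure $C^0$-close to $J_D$ has a curve homotopic to $C$ within $Z$. Its class in $H_2(Z)$ is primitive, so it is simple.
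\end{proof}

Let $N$ be a holomorphic line bundle of degree $g-1\ge1$, with Dolbeault operator $\dbar$. Each point $s$ of
\[
\bB_d:=\bigoplus_{k=1}^dH^0(N^k)
\]
defines a spectral curve $C_s=\{\eta^d+s_1\eta^{d-1}+\dots+s_d=0\}\subset N$. We identify $\sigma\in H^0(N^d)$ with $(0,\dots,0,-\sigma)$. If $\sigma$ has only simple zeroes, then $C=C_\sigma$ is smooth and connected. Its normal bundle is $\pi^*N^d$, and $\pi_*\oO_C=\bigoplus_{k=0}^{d-1}N^{-k}$. Hence
\begin{equation}\label{eq:spectral}
\ker D_C^N\cong\bB_d,\qquad \coker D_C^N\cong\bigoplus_{k=1}^dH^1(N^k),
\end{equation}
where the first isomorphism is the derivative of $s\mapsto C_s$.

\begin{example}\label{ex:Kahler}
Suppose $H^0(N)=0$ and $N^2\not\cong K$, as is true for generic $N$. Then $H^1(N^k)=0$ for all $k\ge1$. For $d\ge4$ the bundle $N^d$ has degree at least $2g$, so it has no base points and admits a section with simple zeroes. By \eqref{eq:spectral} and Lemma~\ref{lem:criterion}, $\dbar$ fails stably in degree $d$. In view of Lemma~\ref{lem:deform}, a K\"ahler structure containing a curve with such a normal bundle has a $C^1$-neighborhood on which super-rigidity fails. This applies, for instance, to the plane blown up at $14$ general points of a smooth quartic.
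\end{example}

\subsection{Theta characteristics}\label{sec:theta}

Let $g\ge1$, and suppose now that $\theta:N^2\to K$ is a holomorphic isomorphism. Pair $N$-valued $(0,1)$-forms with sections of $N$ by
\[
(\beta\otimes\zeta)\cdot\xi=\beta\wedge\theta(\zeta\xi).
\]
Fix an area form $\vol$ and a Hermitian metric on $N$, antilinear in its second argument. For smooth $b:\Sigma\to\CC$, define an antilinear zeroth-order term $B_b$ by
\[
B_b\eta\cdot\xi=b\,\langle\xi,\eta\rangle\vol.
\]
In our normalization $\dbar$ is twice the antilinear part of the derivative, so $d(\theta(\eta^2))=\dbar\eta\cdot\eta$. Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int(\dbar+B_b)\eta\cdot\eta=\int b\,|\eta|^2\vol.
\end{equation}
This holds for sections over closed branched covers and for compactly supported sections over punctured ones, with $b$ and $\vol$ pulled back.

\subsection{Proof of Proposition~\ref{prop:fail}}

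Choose the theta characteristic so that $H^0(N)=0$. This is possible on every closed Riemann surface, because the theta constants with half-integer characteristics do not all vanish \cite[Chapter~II, \S1]{Mu}.

The bundle $N^d$ has no base points. For $d=2$ it is $K$. For $d\ge3$, a base point $x$ would give a nonzero section of $N^{2-d}(x)$, which forces $d=3$, $g=2$ and $N\cong\oO(x)$. So we can fix $\sigma\in H^0(N^d)$ with simple zeroes $x_1,\dots,x_m$, where $m=d(g-1)$. We will show that $\dbar+B_{\epsilon b}$ has the required properties for suitable $b$ and small $\epsilon>0$.

\medskip\noindent\textbf{Step 1: Choice of $b$.}
For $s\in\bB_k$, let $\mu_s(z)$ be the sum of $|\eta|^2$ over the points of $C_s$ above $z$, counted with multiplicity. Set
\[
f_b(s)=\int_\Sigma b\,\mu_s\vol=\int_{C_s}|\eta|^2\,\pi^*(b\vol).
\]
This is continuous in $s$, and smooth near $\sigma\in\bB_d$. We claim that $b$ can be chosen so that:
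\begin{enumerate}
\item[(i)] $\operatorname{Re}f_b(s)>0$ for all nonzero $s\in\bB_{d-1}$;
\item[(ii)] $f_b:\bB_d\to\CC$ has a transverse zero at $\sigma$.
\end{enumerate}

If $s\in\bB_{d-1}$ and $\mu_s$ vanishes at every $x_l$, then each $s_k$ has at least $m>\deg N^k$ zeroes, so $s=0$. The scaling $s_k\mapsto r^ks_k$ multiplies $\mu_s$ by $r^2$, and $\bB_{d-1}\setminus\{0\}$ is compact modulo this scaling. Hence there is a constant $c_0>0$ with
\[
\sum_l\mu_s(x_l)\ge2c_0f_1(s)\qquad\text{for all }s\in\bB_{d-1}.
\]
In contrast, $\mu_\sigma(x_l)=0$ for all $l$. If a real smooth density $\rho\vol$ approximates $\sum_l\delta_{x_l}$ well enough, then $f_\rho\ge c_0f_1$ on $\bB_{d-1}$, while $\kappa:=f_\rho(\sigma)/f_1(\sigma)<c_0$. The function $b=\rho-\kappa$ satisfies (i) and $f_b(\sigma)=0$.

Condition (i) survives small complex-valued changes of $b$. Choose $\tau\in H^0(N^d)$ not proportional to $\sigma$. Adding to $b$ a function $b'$ supported away from the $x_l$ changes $f_b(\sigma)$, and the derivatives of $f_b$ in the directions $\tau$ and $i\tau$, by nonzero multiples of the integrals of $b'|\sigma|^{2/d}$ against
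\[
1,\qquad\operatorname{Re}(\tau/\sigma),\qquad\operatorname{Im}(\tau/\sigma).
\]
These three functions are linearly independent. So a small $b'$ keeps $f_b(\sigma)=0$ and makes the two derivatives span $\CC$ over the reals, giving~(ii).

\medskip\noindent\textbf{Step 2: Covers of degree less than $d$.}
Suppose $\epsilon_\nu\to0$ are positive numbers and $\eta_\nu$ solves $(\dbar+B_{\epsilon_\nu b})\eta_\nu=0$ on a cover of degree at most $d-1$, with $\max|\eta_\nu|=1$. Over each point of $\Sigma$, form the monic polynomial of degree $d-1$ whose roots are the values of $\eta_\nu$, supplemented by zeroes if necessary.

Its coefficients $s^\nu_k$ are continuous, uniformly bounded sections of $N^k$. They satisfy $|\dbar s_k^\nu|\le C\epsilon_\nu$ away from the finitely many critical values, and hence on all of $\Sigma$ in the weak sense. By elliptic estimates, a subsequence converges uniformly to some $s\in\bB_{d-1}$. Continuity of roots gives $s\ne0$ and $\mu_{s^\nu}\to\mu_s$. But \eqref{eq:stokes} says that $\int b\,\mu_{s^\nu}\vol=0$, so $f_b(s)=0$, contradicting (i). Thus $\dbar+B_{\epsilon b}$ is $(d-1)$-rigid for small $\epsilon>0$.

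\medskip\noindent\textbf{Step 3: A regular curve of degree $d$.}
Introduce an auxiliary parameter $c\in\CC$, and let $J_{\epsilon,c}$ be the almost complex structure defined by $\dbar+B_{\epsilon b+c}$. By the computation preceding \eqref{eq:stokes}, the $2$-form
\begin{equation}\label{eq:form}
d\big(\theta(\eta^2)\big)+|\eta|^2\pi^*\big((\epsilon b+c)\vol\big)
\end{equation}
on the total space vanishes on every $J_{\epsilon,c}$-complex line. Write $f_b(v)$ for the integral of $|\eta|^2\pi^*(b\vol)$ over a closed surface $v$. Then every $J_{\epsilon,c}$-holomorphic curve satisfies
\begin{equation}\label{eq:balance}
\epsilon f_b(v)+cf_1(v)=0.
\end{equation}

By \eqref{eq:spectral}, the $J_{0,0}$-holomorphic curve $C=C_\sigma$ has cokernel $H^1(N^2)\cong\CC$. We claim that the variations of $c$ span this cokernel. Otherwise, for some $c\ne0$ there is a deformation $v_t$ of $C$ that solves the $J_{0,tc}$-holomorphic curve equation up to $O(t^2)$. Integrating \eqref{eq:form} over $v_t$ gives $tc\,f_1(C)=O(t^2)$, which is impossible since $f_1(C)>0$.

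By the implicit function theorem, the pairs $(v,c)$ near $(C,0)$ with $v$ a $J_{\epsilon,c}$-holomorphic curve form a manifold $\mM_\epsilon$. It has the dimension of $\bB_d$ and depends smoothly on small $\epsilon$. For dimensional reasons, $\mM_0$ consists of the pairs $(C_s,0)$. By (ii), $f_b/f_1$ has a transverse zero on $\mM_0$, and hence a nearby transverse zero on $\mM_\epsilon$.

By \eqref{eq:balance}, $c=-\epsilon f_b/f_1$ on $\mM_\epsilon$. So for small $\epsilon>0$, the projection $c:\mM_\epsilon\to\CC$ has a transverse zero. Such a point is a Fredholm regular $J_{\epsilon,0}$-holomorphic curve. It is close to $C$, hence embedded and of degree $d$, and Lemma~\ref{lem:criterion} completes the proof.\qed

\section{Paths of invertible operators}\label{sec:wall}

This section proves Proposition~\ref{prop:path}. Let $\cC$ be the affine Banach space of operators $\dbar+A:W^{1,4}\to L^4$ on $N$, where $A$ is a real-linear zeroth-order term of class $L^4$. Let $\cC^\times$ be the open subset of invertible operators and $\wW$ the subset of operators with one-dimensional kernel. The \textbf{gauge group} $C^\infty(\Sigma,\CC^*)$ acts on all three sets.

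The determinant line bundle over $\cC$ has a canonical orientation, which is the complex one at complex-linear operators \cite[Appendix~A.2]{MS}. It gives each invertible operator a \textbf{sign}, which is locally constant and gauge invariant.

\subsection{The operators of Lee and Parker}

\begin{lemma}\label{lem:LP}
There exist smooth uniformly super-rigid operators of both signs.
\end{lemma}
\begin{proof}
Give $N$ the holomorphic structure of a theta characteristic, and let $D=\dbar+B_\tau$ for a constant $\tau>0$, as in \S\ref{sec:theta}. For a compactly supported section over any punctured covering, \eqref{eq:stokes} gives $\tau\|\eta\|_{L^2}\le C\|D\eta\|_{L^2}$. The Weitzenb\"ock identity gives
\[
\|\nabla\eta\|_{L^2}^2\le C\big(\|\dbar\eta\|_{L^2}^2+\|\eta\|_{L^2}^2\big).
\]
The constants depend only on pointwise bounds on $\Sigma$, not on the covering. This proves \eqref{eq:uniform}.

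Consider the antilinear map $\ker\dbar\to\coker\dbar$ induced by $B_1$. For holomorphic $\eta\ne0$ we have $\int B_1\eta\cdot\eta>0$, whereas $\int\dbar\xi\cdot\eta=0$ for all $\xi$. The map is therefore injective, and so bijective. For small $\tau>0$, the sign of $D$ is the sign of its determinant with respect to the complex orientations, namely $(-1)^{h^0(N)}$. For $g\ge1$, theta characteristics of both parities exist \cite{A}.
\end{proof}

\subsection{The wall}

\begin{lemma}\label{lem:wall}
The gauge group has at most two orbits on the set of connected components of $\cC^\times$.
\end{lemma}
\begin{proof}
By the similarity principle, nontrivial elements of the kernel of an operator in $\cC$, or of its adjoint, are continuous and have finitely many zeroes. For $k=1,2$, let $\pP_k$ be the set of tuples $(D,\eta_1,\dots,\eta_k)$ with $D\in\cC$ and $\eta_1,\dots,\eta_k\in\ker D$ linearly independent.

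\medskip\noindent\textbf{Step 1: Transversality.}
For any such tuple, the $\eta_l$ are pointwise linearly independent over the reals on some nonempty open set. (This observation is due to Eftekhary \cite{E}, cf.~\cite{DW1}.) Indeed, if $\eta_2=f\eta_1$ away from the zeroes of $\eta_1$ with $f$ real, then $\dbar f=0$ and $f$ is constant. On this open set the sections $A\eta_l$ can be prescribed independently by choosing $A$, and no nontrivial solution of the adjoint equation vanishes identically there. So $A\mapsto(A\eta_1,\dots,A\eta_k)$ is onto $(\coker D)^k$.

It follows that $\pP_k$ is a Banach manifold whose projection to $\cC$ is Fredholm of index~$0$. The case $k=1$ also shows that $\wW$ is a smooth hypersurface, and that near any of its points it is the complement of~$\cC^\times$.

The projections $\pP_2\to\cC$ and $\pP_2\to\pP_1$ have index~$0$. Their derivatives everywhere have kernel of dimension at least two, since $\eta_2$ can be varied in the span of $\eta_1$ and $\eta_2$. A path transverse to either projection therefore misses its image. By Smale's transversality theorem \cite{S}, any path in $\cC$ or $\pP_1$ whose endpoints have kernel of dimension at most one can be perturbed, with fixed endpoints, to have this property throughout. In particular, $\cC^\times\cup\wW$ is connected.

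\medskip\noindent\textbf{Step 2: The wall is connected up to gauge.}
Let $(\dbar+A,\eta)\in\pP_1$, and set $a=A\eta/\eta$, a $(0,1)$-form of class $L^4$. Every operator on the segment from $\dbar+A$ to $\dbar+a$ annihilates $\eta$. Write $a=a_0+\dbar f$ with $a_0$ smooth and $f\in W^{1,4}$. The path
\[
(\dbar+a-t\,\dbar f,\ e^{tf}\eta),\qquad t\in[0,1],
\]
lies in $\pP_1$ and ends at a smooth holomorphic structure with a nontrivial holomorphic section.

Such pairs are classified up to gauge by their zero divisors, which form the connected space $\operatorname{Sym}^{g-1}\Sigma$, and paths of divisors lift to paths of pairs. Thus any two points of $\pP_1$ can be joined by a path after applying a gauge transformation to one of them. By Step~1, the same is true of $\wW$.

\medskip\noindent\textbf{Step 3: Conclusion.}
Each point of $\wW$ lies in the closure of at most two components of $\cC^\times$, and these components do not change along a path in $\wW$. Since $\cC^\times\cup\wW$ is connected, every component has a point of $\wW$ in its closure. The lemma now follows from Step~2.
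\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:path}]
The two operators of Lemma~\ref{lem:LP} have different signs, so they represent different orbits of components. By Lemma~\ref{lem:wall}, every component of $\cC^\times$ contains a gauge transform of one of them, and this transform is uniformly super-rigid. Smooth operators are dense in $\cC$. Hence two smooth operators in the same component are joined within it by a piecewise linear path with smooth vertices, which we reparametrize to be smooth.
\end{proof}

\section{Changing $J$ in a thin tube}\label{sec:tube}

We now prove Proposition~\ref{prop:realize}.

\medskip\noindent\textbf{Step 1: Making the path constant near $P$.}
Near a point of $P$, choose a holomorphic coordinate $z=x+iy$ and a complex trivialization, so that $D_t=\partial_x+i\partial_y+A_t(z)$. Put $R_t=A_0-A_t$. For small $\delta>0$, choose a logarithmic cutoff function $\chi$ with values in $[0,1]$ that equals $1$ near $0$, is supported in $\{|z|<\delta\}$, and satisfies $|z||d\chi|\le\delta$. Define
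\[
D_t'=D_t+\chi R_t,\qquad G_t=1-\tfrac12\chi\,\bar z\,R_t(0).
\]
Then $G_t=1+O(\delta)$ and $(\partial_x+i\partial_y)G_t=-\chi R_t(0)+O(\delta)$. Hence
\[
|G_t^{-1}D_t'G_t\eta-D_t\eta|\le C\delta\,(|\eta|+|\nabla\eta|).
\]
Do this at every point of $P$. Then $D_0'=D_0$, each $D_t'$ equals $D_0$ near $P$, and $G_t^*D_t'\to D_t$ in $C^0$ as $\delta\to0$, uniformly in $t$. For small $\delta$ we have $G_1^*D_1'\in\mathcal V$, and all $D_t'$ are invertible if all $D_t$ are.

We may therefore assume that $D_t=D_0+A_t$, where the $A_t$ are now global zeroth-order terms supported in a fixed compact subset of $\Sigma\setminus P$, and $A_0=0$. It remains to realize $D_1$ exactly.

\medskip\noindent\textbf{Step 2: The construction.}
Use the metric $\omega(\cdot,J\cdot)$ to split $u^*TM=T\Sigma\oplus N$ orthogonally. The exponential map embeds a thin disk bundle over the supports of the $A_t$, and no other part of the thin disk bundle meets its image. For $\eta\in N_z$, the map $\Gamma=-(A_t\eta)\circ j:T_z\Sigma\to N_z$ is antilinear. So
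\[
\begin{pmatrix}0&\Gamma^{\mathrm T}\\ \Gamma&0\end{pmatrix}
\]
is a symmetric endomorphism that anticommutes with $J$. Transport it radially to $\exp\eta$ with a Hermitian connection, and call the result $Y_t(\eta)$. This is the first-order deformation used in \cite[Lemma~5.27]{W}.

Choose a smooth function $\beta:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Set
\[
\beta_\nu(r)=\beta\Big(\frac{-\log r}{\nu}\Big),\qquad
Y^\nu(\exp\eta)=Y_{\beta_\nu(|\eta|)}(\eta),\qquad
J_\nu=J\,e^{-JY^\nu}.
\]
Since $JY^\nu$ is symmetric and anticommutes with $J$, the structure $J_\nu$ is compatible with $\omega$. Moreover $J_\nu=J+Y^\nu+O(|Y^\nu|^2)$.

The tensor $Y^\nu$ vanishes for $|\eta|\ge e^{-\nu}$, and $|r\beta_\nu'(r)|\le C/\nu$. Hence $|Y^\nu|\le C|\eta|$ and $|\nabla Y^\nu|\le C$, which proves (1) and (2). For $|\eta|\le e^{-2\nu}$ we have $Y^\nu=Y_1$. By \eqref{eq:normal} the new normal operator is $D_1$, which proves~(3).

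\medskip\noindent\textbf{Step 3: No new curves near $u$.}
Suppose the graphs of sections $\eta=\eta_\nu$ are $J_\nu$-holomorphic and $\eta_\nu\to0$ in $C^1$. All blocks of $J_\nu-J$ are $O(|\eta|)$, and the lower left block is $-(A_{\beta_\nu(|\eta|)}\eta)\circ j+O(|\eta|^2)$. Equation \eqref{eq:graph} thus gives
\[
\big|D_0\eta+A_{\beta_\nu(|\eta|)}\eta\big|\le C\big(|\eta|^2+|\nabla\eta|^2\big),
\]
with $C$ independent of $\nu$. Assume $\rho:=\max|\eta|>0$, and let $t=\beta_\nu(\rho)$. Then
\[
\big|(A_{\beta_\nu(|\eta|)}-A_t)\eta\big|\le\frac C\nu\,|\eta|\log\frac{\rho}{|\eta|}\le\frac{C\rho}{\nu}.
\]
Since $\rho\le C\|\eta\|_{W^{1,4}}$, we conclude that
\[
\|D_t\eta\|_{L^4}\le C\big(\nu^{-1}+\|\eta\|_{C^1}\big)\|\eta\|_{W^{1,4}}.
\]
The inverses of the operators $D_t:W^{1,4}\to L^4$ are bounded uniformly in $t\in[0,1]$. For large $\nu$ the inequality therefore forces $\eta=0$, proving (4).\qed

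\appendix
\section{Perturbations of low regularity}

We use the following form of Gromov compactness.

\begin{thm}[Ivashkovich and Shevchishin {\cite[Theorem~1.1]{IS}}]\label{thm:IS}
Let $v_\nu$ be closed $J_\nu$-holomorphic curves of bounded genus and area, contained in a compact set on which $J_\nu\to J$ uniformly. Then a subsequence converges to a stable nodal $J$-holomorphic curve. After reparametrization, the maps converge uniformly. Away from the nodes they converge in $W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$, and the complex structures of the domains converge smoothly.
\end{thm}

\begin{lemma}\label{lem:C1}
Let $v_\nu:(S,j_\nu)\to(M,J_\nu)$ be holomorphic, with $J_\nu$ bounded in $C^1$. If $j_\nu$ converges smoothly and $v_\nu\to v$ in $W^{1,4}$, then $v_\nu\to v$ in $C^1$.
\end{lemma}
\begin{proof}
In local charts, $J_\nu\circ v_\nu$ is bounded in $W^{1,4}$. The elliptic estimates of \cite[\S B.4]{MS} then bound $v_\nu$ in $W^{2,4}$, which embeds compactly in~$C^1$.
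\end{proof}

\begin{lemma}\label{lem:C0}
Let $v:(S,j)\to(X,J)$ be a Fredholm regular curve in an almost complex manifold. Every smooth $J'$ that is sufficiently $C^0$-close to $J$ near $v(S)$ has a curve $v':(S,j')\to(X,J')$. As $J'\to J$, we can arrange that $j'\to j$ smoothly and $v'\to v$ in $W^{1,4}$.
\end{lemma}
\begin{proof}
Let $j'$ vary in a Teichm\"uller slice through $j$. For small $\xi\in W^{1,4}(v^*TX)$, let $v_\xi=\exp_v\xi$, and let $\Pi_\xi:v^*TX\to v_\xi^*TX$ be $J$-linear parallel transport. For a continuous endomorphism $h$ of $v^*TX$, let $\mathcal F(h,j',\xi)\in L^4$ be the $(j,J)$-antilinear part of
\[
\Pi_\xi^{-1}dv_\xi+(J+h)\,\Pi_\xi^{-1}dv_\xi\circ j'.
\]
The map $\mathcal F$ is smooth, and regularity says that its derivative in $(j',\xi)$ at $(0,j,0)$ is surjective. The implicit function theorem gives solutions $(j'(h),\xi(h))$ of $\mathcal F=0$ that depend continuously on small $h$ and equal $(j,0)$ at $h=0$.

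For $\zeta$ in a small closed ball of $C^0(v^*TX)$, set
\[
h_\zeta=\Pi_\zeta^{-1}(J'-J)(v_\zeta)\,\Pi_\zeta.
\]
If $J'$ is close to $J$, then $\zeta\mapsto\xi(h_\zeta)$ maps this ball continuously into a small $W^{1,4}$-ball, which is a relatively compact subset of it. Schauder's theorem provides a fixed point $\xi$.

For this $\xi$, the form $\Pi_\xi^{-1}(dv_\xi+J'dv_\xi\circ j')$ has vanishing $(j,J)$-antilinear part. It is also antilinear for the nearby structures $(j',J+h_\xi)$, so it vanishes. Thus $v_\xi$ is $J'$-holomorphic, and it is smooth by elliptic regularity.
\end{proof}

\begin{lemma}\label{lem:deform}
Let $u$ be an immersed Fredholm regular $J$-holomorphic curve of index~$0$, and let $J_\nu\to J$ in $C^1$. For large $\nu$ there are $J_\nu$-holomorphic curves $u_\nu$ converging to $u$ in $C^1$. Any two such sequences eventually agree up to reparametrization. Under suitable identifications of the normal bundles, $D_{u_\nu}^N\to D_u^N$ in~$C^0$.
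\end{lemma}
\begin{proof}
Existence follows from Lemmas~\ref{lem:C0} and~\ref{lem:C1}. As a function of $(z,\eta,\nabla\eta)$, the expression $F_{J_\nu}$ in \eqref{eq:graph} converges to $F_J$ in $C^1$. If $\xi$ is the difference of two solutions that tend to $0$ in $C^1$, the mean value theorem therefore gives
\[
|D_u^N\xi|\le o(1)\,(|\xi|+|\nabla\xi|).
\]
Since $D_u^N$ is invertible, $\xi=0$ for large~$\nu$.

Write $u_\nu$ as the graph of a section $\sigma_\nu$, and use $(z,\eta)\mapsto(z,\sigma_\nu(z)+\eta)$ as its tubular neighborhood. The derivative of this map is
\[
S_\nu=\begin{pmatrix}1&0\\ \nabla\sigma_\nu&1\end{pmatrix},
\]
which is independent of $\eta$ and tends uniformly to the identity. The pulled back structures $S_\nu^{-1}J_\nu(z,\sigma_\nu+\eta)S_\nu$, together with their first derivatives in $\eta$, thus converge uniformly along the zero section to those of $J$. The last claim now follows from \eqref{eq:normal}.
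\end{proof}

\end{document}
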